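\documentclass{amsart}

\usepackage{amsthm,amssymb,hyperref}
\usepackage{thm-restate}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\from}{\colon\thinspace}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\putinbox}[1]{\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\medskip}

\begin{document}

\title[Polynomial automorphisms, Cremona groups, and trees]{Polynomial automorphism groups, Cremona groups, and their actions on trees}
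\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over any field, and in any dimension $n\ge 3$, the group of polynomial automorphisms of affine space and the Cremona group are acylindrically hyperbolic. A single convexity criterion makes both groups act on trees. For polynomial automorphisms its input is a degree inequality, which we prove with the Cartier operator. The tame group fixes a vertex of the resulting tree and the whole group does not, so wild automorphisms exist in every dimension at least three and in every characteristic. We also construct homomorphisms onto $\bZ$ which kill all tame and all locally finite automorphisms. In particular, the group of automorphisms with Jacobian one is not simple and is not generated by exponentials. Examples and questions are collected at the end.
\end{abstract}
\maketitle

\section{Introduction}

This paper joins two lines of work on groups of algebraic transformations. The older one looks for generators and normal subgroups of the group $\Aut(\bA^n_k)$ of polynomial automorphisms over a field $k$. An automorphism is \emph{elementary} if it adds to one variable a polynomial in the others. It is \emph{tame} if it is a product of affine and elementary automorphisms, and \emph{wild} otherwise. Jung and van der Kulk showed that everything is tame when $n=2$ \cite{Jung,vdK}. Nagata proposed a wild automorphism for $n=3$ \cite{Nagata}, and Shestakov--Umirbaev confirmed its wildness in characteristic zero \cite{SU}; see also \cite{Kuroda}. To our knowledge no wild automorphism was known for $n\ge4$, or in positive characteristic. The usual candidates become tame when variables are added \cite{Smith,BEW}. Larger generating sets have been proposed, using exponentials of locally nilpotent derivations \cite[Section 2.1]{vdE} or locally finite automorphisms \cite{FM}. Danilov proved that the Jacobian one subgroup $\SAut(\bA^2_k)$ is not simple \cite{Danilov}, and we know of no such result for $n\ge3$.

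The newer line studies these groups through their actions on hyperbolic spaces. Cantat--Lamy \cite{CL} and Lonjou \cite{Lonjou} produced normal subgroups of the plane Cremona group $\Bir(\bP^2_k)$ in this way. That group is \emph{acylindrically hyperbolic} \cite{DGO,Osin}. So is $\Aut(\bA^2_k)$, by Minasyan--Osin \cite{MO}, and so is the tame group in dimension three and characteristic zero, by Lamy--Przytycki \cite{LP}. Abbott--Manning study actions which are acylindrical along a quasi-isometrically embedded subgroup, and the plane Cremona group is one of their examples \cite[Example 7.2]{AM}. The Cremona examples there depend on the Hodge index theorem for surfaces. Our first result supplies a substitute in all higher dimensions.

\begin{restatable}{theorem}{mainah}\label{thm:ah}
Let $k$ be a field and $n\ge3$. Each of the groups $\Aut(\bA^n_k)$, $\SAut(\bA^n_k)$ and $\Bir(\bP^n_k)$ acts on a simplicial tree with a loxodromic WPD element. In particular, each is acylindrically hyperbolic and none is simple.
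\end{restatable}

For Cremona groups, parts of this statement have precedents. Blanc--Lamy--Zimmermann proved non-simplicity over subfields of $\mathbb C$, using the minimal model program and the boundedness of Fano varieties \cite{BLZ}. Lin--Shinder gave another proof, valid for many pairs $(k,n)$ \cite{LS}. Zikas showed that $\Bir(\bP^3_{\mathbb C})$ is a free product \cite{Zikas}, which gives acylindrical hyperbolicity in that case. Our tree for $\Bir(\bP^n_k)$ is modeled on the links of conic bundles used in \cite{BLZ}, but its construction is elementary and works in every characteristic.

For polynomial automorphisms, the construction also answers the questions about generators. Call $g$ \emph{locally finite} if the degrees of its powers are bounded.

\begin{restatable}{theorem}{mainchi}\label{thm:chi}
Let $k$ be a field, $n\ge3$ and $D\ge1$. There is a homomorphism $\chi\from\Aut(\bA^n_k)\to\bZ$, surjective on $\SAut(\bA^n_k)$, whose kernel contains all tame automorphisms, all locally finite automorphisms, and all automorphisms of degree at most $D$.
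\end{restatable}

Thus wild automorphisms exist for every $n\ge3$ and every $k$; see Example~\ref{ex:wild}. Exponentials are locally finite, as are all elements of algebraic subgroups. So $\Aut(\bA^n_k)$ is not generated by its algebraic subgroups, and the exponential generators conjecture fails for every $n\ge3$.

Both theorems come from the following structure. A function on a multiplicative semigroup is \emph{additive} if it takes products to sums.

\begin{definition}\label{def:ties}
Let $G$ act by automorphisms on a commutative semigroup $M$ which is generated by one orbit $X=Go$. A \emph{tie system} consists of a $G$--set $\mc V$, a $G$--set $\mc S=\bigsqcup_{V\in\mc V}\mc S_V$ with $g\mc S_V=\mc S_{gV}$, and additive functions
\[
d_V\from M\to\bZ_{\ge0}\quad (V\in\mc V),\qquad s\from M\to\bZ\quad(s\in\mc S),
\]
with $d_{gV}(gf)=d_V(f)$ and $(gs)(gf)=s(f)$. We call $f$ a \emph{tie for $V$} if $s(f)=0$ for some $s\in\mc S_V$. We require:
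\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} No element of $X$ is a tie.
\item\label{T2} If $f$ is a tie for $V$, then $d_V(f)<d_{V'}(f)$ for all $V'\ne V$.
\end{enumerate}
\end{definition}

One should think of $M$ as a convex cone cut by hyperplanes $s=0$. Axiom~\ref{T2} keeps the hyperplanes belonging to different $V$ apart, and this produces a tree. For polynomial automorphisms, $X$ consists of the products of the $n$ members of a coordinate system.

The idea of moving along a segment of divisors and watching the minimizing model change comes from the Sarkisov program \cite{HM}. Our degree inequality (Proposition~\ref{prop:ineq}) is a relative of the one in \cite{SU}. Its proof adapts the argument that $F$--pure pairs are log canonical \cite{HW}. The inequality for Cremona groups (Proposition~\ref{prop:nf}) is a version of Sarkisov's argument for conic bundles \cite{Sarkisov}.

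\subsection*{Outline}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:criterion} turns a tie system into a tree. Section~\ref{sec:ineq} proves the degree inequality. Section~\ref{sec:poly} deduces Theorem~\ref{thm:chi} and the polynomial case of Theorem~\ref{thm:ah}. Section~\ref{sec:cremona}, which does not depend on the previous two, treats Cremona groups. Sections~\ref{sec:examples} and~\ref{sec:questions} contain examples and questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Trees}
Let $G$ act on a tree $T$. A loxodromic element $h$ is \emph{WPD} if for all $p\in T$ and $\varepsilon>0$ there is a $j$ such that only finitely many elements of $G$ move both $p$ and $h^jp$ by at most $\varepsilon$. A group with such an element is virtually cyclic or acylindrically hyperbolic \cite[Theorem 1.2]{Osin}. An acylindrically hyperbolic group has a nontrivial free normal subgroup \cite[Section 8]{DGO}, so it is not simple.

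\begin{lemma}[{\cite[Corollary 4.3]{MO}}]\label{lem:wpd}
If two vertices on the axis of a loxodromic element $h$ have finite common stabilizer, then $h$ is WPD.
\end{lemma}

Two subsets $A,A'$ of a set $X$ are \emph{nested} if one of $A$ and $X\setminus A$ is disjoint from one of $A'$ and $X\setminus A'$.

\begin{theorem}[{Dunwoody, see \cite[Section II.1]{DD}}]\label{thm:dunwoody}
Let $\mc E$ be a $G$--invariant family of pairwise nested, nonempty, proper subsets of a $G$--set $X$. Suppose that $\mc E$ is closed under complements, and that any two points are separated by finitely many members of $\mc E$. Then $G$ acts on a tree with oriented edge set $\mc E$. There is an equivariant map $\xi\mapsto\bar\xi$ from $X$ to the vertices, such that the edges of the geodesic from $\bar\xi$ to $\bar\xi'$ are the members of $\mc E$ containing $\xi'$ but not $\xi$.
\end{theorem}

\subsection{The Cartier operator}
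Let $k$ be a finite field, $q$ a power of $|k|$, and $E=k(\tau_1,\dots,\tau_n)$ a rational function field. Write $d\tau=d\tau_1\wedge\dots\wedge d\tau_n$ and $\dlog\tau=d\tau/(\tau_1\cdots\tau_n)$. The iterated Cartier operator is the $k$--linear map $C=C_E\from\Omega^n_{E/k}\to\Omega^n_{E/k}$ determined by $C(g^q\eta)=g\,C(\eta)$ for $g\in E$, and
\begin{equation}\label{eq:cartier}
C(\tau^I\dlog\tau)=\begin{cases}\tau^{I/q}\dlog\tau&\text{if $q$ divides every entry of $I\in\bZ^n$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
The operator $C$ does not depend on the choice of generators $\tau$; see \cite[Section 1.3]{BK}. We will evaluate it in several systems of generators.

\begin{lemma}\label{lem:cartierdeg}
Let $\delta$ be a weighted degree on $k(\tau)$, with weights of sum $|\delta|$. Let $\omega=\varphi\,d\tau$ with $\delta(\varphi)=0$. If $C(F\omega)=F'\omega$ and $F'\neq0$, then
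\[
q\,\delta(F')\le\delta(F)-(q-1)|\delta|.
\]
\end{lemma}

\begin{proof}
Write $F\omega=PQ^{-q}\dlog\tau$ with $P,Q\in k[\tau]$. By~\eqref{eq:cartier} we have $F'\omega=P'Q^{-1}\dlog\tau$, where the monomials of $P'$ are $q$th roots of monomials of $P$. Hence
\[
q(\delta(F')+|\delta|)=q\,\delta(P')-q\,\delta(Q)\le\delta(P)-q\,\delta(Q)=\delta(F)+|\delta|.\qedhere
\]
\end{proof}

\section{A criterion for acting on a tree}\label{sec:criterion}

Fix a tie system. Say that $s\in\mc S_V$ \emph{separates} two points $\xi,\xi'\in X$ if $s(\xi)$ and $s(\xi')$ have opposite signs; we then also say that $V$ separates them. Let $S(\xi,\xi')\subseteq\mc V$ be the set of such $V$. We use one observation repeatedly:
\begin{equation}\label{eq:segment}
\text{if $s(f)s(f')<0$, then $s(f^\alpha f'^\beta)=0$ for some integers $\alpha,\beta>0$.}
\end{equation}

\begin{proposition}\label{prop:tree}
\leavevmode
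\begin{enumerate}
\item\label{it:finite} The pairs $(d_V(\xi),d_V(\xi'))$, for $V\in S(\xi,\xi')$, are pairwise incomparable in the product order. In particular $S(\xi,\xi')$ is finite.
\item\label{it:tree} There are a $G$--tree $T$ and an equivariant map $\xi\mapsto\bar\xi$ from $X$ to its vertices, such that $\bar\xi=\bar\xi'$ exactly when $S(\xi,\xi')=\emptyset$. If $S(\xi,\xi')$ and $S(\xi',\xi'')$ are disjoint, then the geodesics $[\bar\xi,\bar\xi']$ and $[\bar\xi',\bar\xi'']$ share no edge.
\end{enumerate}
\end{proposition}

\begin{proof}
If $V\in S(\xi,\xi')$, then some $\xi^\alpha\xi'^\beta$ is a tie for $V$. By~\ref{T2}, no $V'\neq V$ satisfies both $d_{V'}(\xi)\le d_V(\xi)$ and $d_{V'}(\xi')\le d_V(\xi')$. Antichains in $\bZ_{\ge0}^2$ are finite, so \eqref{it:finite} holds.

For \eqref{it:tree}, discard every $s$ which has constant sign on $X$, and every $V$ for which nothing is left of $\mc S_V$. Each remaining $s$ vanishes somewhere on $M$. By~\ref{T1}, the signs of the functions in $\mc S_V$ partition $X$; call the parts \emph{$V$--classes}. Let $\mc E$ consist of all $V$--classes and their complements. If a $V$--class separates $\xi$ from $\xi'$, then $V\in S(\xi,\xi')$ and the class contains one of the two points. So everything follows from Theorem~\ref{thm:dunwoody} once we know that $\mc E$ is nested. Distinct $V$--classes are disjoint, so it remains to compare $V$ with some $V'\ne V$.

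Let $U_V$ be the set of $f\in M$ with $d_V(f)<d_{V''}(f)$ for all $V''\ne V$. It is closed under products, and it contains all ties for $V$ and no tie for $V'$. By~\eqref{eq:segment}, each $s'\in\mc S_{V'}$ has constant nonzero sign on $U_V$. Let $P'$ be the set of $\xi\in X$ at which every $s'\in\mc S_{V'}$ has that sign. Define $P$ in the same way with $V$ and $V'$ exchanged.

\begin{claim*}
$X=P\cup P'$.
\end{claim*}

Suppose $\xi$ lies in neither set. Choose $s\in\mc S_V$ whose sign at $\xi$ is opposite to its sign on $U_{V'}$. Choose $s'\in\mc S_{V'}$ whose sign at $\xi$ is opposite to its sign on $U_V$. Take $f$ with $s(f)=0$, so that $f\in U_V$. By~\eqref{eq:segment}, $s'$ vanishes at some $f'=f^\alpha\xi^\beta$. Then $f'\in U_{V'}$ and $s(f')=\beta s(\xi)$, contradicting the choice of $s$. This proves the claim.

The set $P$ is a $V$--class or is empty. Hence each $V$--class, or else its complement, lies in $X\setminus P$. The same holds for $V'$ and $X\setminus P'$. These two sets are disjoint by the claim, so $\mc E$ is nested.
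\end{proof}

If $g\in G$ fixes $\bar\xi$, then every $s$ has the same sign at $\xi$ and $g\xi$. So an element fixing both $\bar\xi$ and $\bar\xi'$ permutes the members of $\mc S$ which separate $\xi$ from $\xi'$, and preserves $S(\xi,\xi')$.

\begin{lemma}\label{lem:axis}
Suppose $S(o,\nu o)=\{V_0\}$ for some $\nu\in G$. Let $a,b\in G$ fix $o$, and suppose that neither $b^{-1}\nu^{-1}V_0$ nor $\nu aV_0$ equals $V_0$. Then $h=\nu a\nu b$ is loxodromic on $T$, and its axis passes through the images of
\[
o_{-1}=b^{-1}\nu^{-1}o,\qquad o_0=o,\qquad o_1=\nu o,\qquad o_2=\nu a\nu o.
\]
If only finitely many elements fix these four vertices, then $h$ is WPD.
\end{lemma}

\begin{proof}
We have $ho_{-1}=o_1$ and $ho_0=o_2$, so the rule $o_{j+2}=ho_j$ defines $o_j$ for all $j\in\bZ$. For $j=-1,0,1$ the set $S(o_j,o_{j+1})$ has a single element, namely $b^{-1}\nu^{-1}V_0$, $V_0$ and $\n u aV_0$ respectively. By $h$--invariance, consecutive sets $S(o_j,o_{j+1})$ are always nonempty and disjoint. So the geodesics $[\bar o_j,\bar o_{j+1}]$ concatenate without backtracking to an axis for $h$. Now apply Lemma~\ref{lem:wpd} to $\bar o_{-1}$ and $\bar o_2$.
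\end{proof}

\section{A degree inequality}\label{sec:ineq}

\subsection{Planes and lines}
Let $K$ be a field. A \emph{plane over $K$} is a subspace $V=K+Ku+Kv$ of $K[x,y]$ with $K[u,v]=K[x,y]$. A \emph{line} of $V$ is a two-dimensional subspace $L$ with $K\subset L\subset V$. Choose $u,v$ so that $L=K+Kv$. For nonzero $f\in K[x,y]$, let $d_V(f)$ be its total degree in $u,v$. The leading form of $f$ is $v^j$ times a form of some degree $i$ not divisible by $v$. Put
\[
s_{V,L}(f)=j-i.
\]
The functions $d_V$ and $s_{V,L}$ are additive and independent of the choice of $u,v$. For distinct lines $L,L'$ of $V$ we have
\begin{equation}\label{eq:twolines}
s_{V,L}+s_{V,L'}\le0.
\end{equation}
The Jung--van der Kulk theorem, in its amalgamated product form \cite{vdK,Nagata}, says that the incidence graph of planes and lines is a tree. We denote this tree by $T_K$.

\begin{lemma}\label{lem:planes}
Let $V\ne V'$ be planes over $K$. Let $L\subset V$ and $L'\subset V'$ be the first and last lines on the geodesic from $V$ to $V'$ in $T_K$. If $f\notin K$ and $s_{V,L}(f)\le0$, then $s_{V',L'}(f)>0$ and $d_{V'}(f)>d_V(f)$.
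\end{lemma}

\begin{proof}
By~\eqref{eq:twolines} and induction along the geodesic, we may assume $L=L'=K+Kv$. Then $V=L+Ku$ and $V'=L+K(u+P(v))$, with $\deg P\ge2$. Extend the degree in $v$ to an algebraic closure of $K((1/v))$, and factor $f=\varphi(v)\prod_\alpha(u-\alpha)$. Then
\begin{align*}
d_V(f)&=\deg\varphi+\textstyle\sum_\alpha\max\{1,\deg\alpha\},\\
d_{V'}(f)&=\deg\varphi+\textstyle\sum_\alpha\max\{1,\deg(\alpha+P)\}.
\end{align*}
Let $i,j$ and $i',j'$ be the integers defining $s_{V,L}(f)$ and $s_{V',L}(f)$. Then $i$ counts the roots with $\deg\alpha\le1$, and $j$ is the sum of $\deg\varphi$ and the degrees of the other roots. The same holds for $i',j'$ with $\alpha+P$ in place of $\alpha$. Since $j\le i$ and $f\notin K$, we have $i>0$.

Let $i''$ be the number of roots with $\deg\alpha=\deg P$. Then $i'\le i''\le j/2\le i/2$, while $j'\ge 2i$. Thus $j'>i'$. Comparing the two displayed formulas root by root gives $d_{V'}(f)-d_V(f)\ge(\deg P-1)(i-i'')>0$.
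\end{proof}

\subsection{A plane with bad reduction}
We identify $\Aut(\bA^n_k)$ with the automorphism group of the polynomial ring.

\putinbox{In this section and the next, $r=n-2\ge1$, $B=k[z_1,\dots,z_r]$, $K=k(z_1,\dots,z_r)$, $R=B[x,y]$ and $G=\Aut_k(R)$. We fix $m\in\{2,3\}$ which is nonzero in $k$, an integer $N\ge6$, and a nonzero $t\in B$ divisible by $(z_1\cdots z_r)^N$. We set
\[\Delta=t^2x+y^m,\qquad V_0=K+Ky+K\Delta.\]}

Note that $V_0$ is a plane over $K$. Let $\mc V$ be its $G$--orbit, as a subset of the fraction field of $R$. A translate $V=gV_0$ is a plane over $gK$. This field is determined by $V$, since it consists of those $\lambda$ with $\lambda V\subseteq V$; we call it the \emph{base} of $V$. Writing $dz=dz_1\wedge\dots\wedge dz_r$, we have
\begin{equation}\label{eq:omega}
\omega:=dx\wedge dy\wedge dz=t^{-2}\,d\Delta\wedge dy\wedge dz.
\end{equation}

\begin{lemma}\label{lem:integral}
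\leavevmode
\begin{enumerate}
\item\label{it:coeff} For nonzero $f\in R$, the coefficient of $y^i\Delta^j$ in the leading form of $f\in K[y,\Delta]$ lies in $t^{-2\lfloor i/m\rfloor}B$.
\item\label{it:stab} $V_0\cap R=B+By+B\Delta$. If $\sigma\in G$ stabilizes $V_0$, then $\sigma B=B$ and $\sigma(t^2)\in k^*t^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $y^m=\Delta-t^2x$, the elements $x^ay^b\Delta^j$ with $0\le b<m$ span $R$ over $B$. Their leading forms $(-t^{-2})^ay^{ma+b}\Delta^j$ involve distinct monomials, so they cannot cancel. This proves \eqref{it:coeff} and the description of $V_0\cap R$.

If $\sigma V_0=V_0$, then $\sigma$ preserves $K$ and $B=K\cap R$, and it takes $1,y,\Delta$ to a $B$--basis of $V_0\cap R$. It therefore multiplies $d\Delta\wedge dy\wedge dz$ by an element of $k^*$. It does the same to $\omega$, so \eqref{eq:omega} finishes the proof.
\end{proof}

\subsection{The inequality}
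An \emph{admissible degree} is a function $\delta$ of one of two kinds:
\begin{itemize}
\item a weighted degree, with positive integer weights, in some system of $n$ generators of $R$, in which case $|\delta|$ is the sum of the weights;
\item a function $d_V$ with $V\in\mc V$, in which case $|\delta|=2$.
\end{itemize}
In both cases $\delta\ge0$ on $R\setminus\{0\}$, and $\delta$ and $\omega$ have the form required in Lemma~\ref{lem:cartierdeg}. For $d_{V_0}$ this follows from~\eqref{eq:omega}, giving weight $1$ to $y,\Delta$ and weight $0$ to each $z_i$.

\begin{proposition}\label{prop:ineq}
Let $L$ be a line of $V\in\mc V$, and let $f\in R$ satisfy $s_{V,L}(f)=0$ and $d_V(f)=2\ell>0$. If $\delta$ is an admissible degree which is nontrivial on the base of $V$, then
\[
\delta(f)\ge\ell\,(|\delta|+N-1).
\]
\end{proposition}

\begin{proof}
By equivariance we may take $V=V_0$. Choose $u,v\in R$ with $V_0=K+Ku+Kv$ and $L=K+Kv$. Some $\delta(z_i)$ is positive, so it suffices to prove
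\begin{equation}\label{eq:goal}
\delta(f)/\ell\ge|\delta|+(N-1)\,\delta(z_1\cdots z_r).
\end{equation}

We first reduce to a finite field. Write $\delta=\delta_0\circ g$, where $g\in G$ and $\delta_0$ is $d_{V_0}$ or a weighted degree in $x,y,z_1,\dots,z_r$. Consider the following data: $t$, $f$, $g^{\pm1}$, $u$ and $v$; the determinant of $1,u,v$ in the basis $1,y,\Delta$; the expansion of $f$ in $K[u,v]$; and the expansions of $g(f)$ and $g(z_i)$ in the generators defining $\delta_0$. Only finitely many elements of $k$ appear as coefficients in their numerators and denominators. Form the ring generated by these and the inverses of the nonzero ones, and reduce modulo a maximal ideal. This preserves the hypotheses and all the numbers in~\eqref{eq:goal}. (The condition $m\neq0$ in $k$ plays no role in this proof.) So we assume that $k$ is finite.

Let $q$ be a power of $|k|$. Write $q-1=i\ell+j$ with $0\le j<\ell$, and put
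\[
F=f^i(uv)^j\in R.
\]
Then $d_{V_0}(F)=2q-2$. The leading form of $f$ is divisible by $v^\ell$ and contains the monomial $u^\ell v^\ell$. Hence the coefficient $c'\in K$ of $(uv)^{q-1}$ in $F$ is nonzero. No other monomial of degree at most $2q-2$ has both exponents congruent to $-1$ modulo $q$. So \eqref{eq:cartier}, applied to the generators $u,v,z_1,\dots,z_r$, gives
\[
C(\lambda F\,du\wedge dv\wedge dz)=du\wedge dv\wedge C_K(\lambda c'\,dz)\qquad(\lambda\in K).
\]
Let $c$ be the coefficient of $(y\Delta)^{q-1}$ in $F\in K[y,\Delta]$. In the same way,
\begin{equation}\label{eq:trace}
C(\lambda F\,d\Delta\wedge dy\wedge dz)=d\Delta\wedge dy\wedge C_K(\lambda c\,dz)\qquad(\lambda\in K).
\end{equation}
The forms $du\wedge dv\wedge dz$ and $d\Delta\wedge dy\wedge dz$ differ by a factor in $K^*$, and $C_K\ne0$. So $c'\ne0$ implies $c\ne0$. By Lemma~\ref{lem:integral}\eqref{it:coeff} and $m\ge2$, the element
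\[
\Theta=t^{2(q-1)}c
\]
is a nonzero element of $t^{q-1}B$. Thus
\begin{equation}\label{eq:lower}
\delta(\Theta)\ge(q-1)N\,\delta(z_1\cdots z_r).
\end{equation}

We now bound $\delta(\Theta)$ from above. Write $\Theta=\sum_Iz^I\Theta_I^q$, where $I$ ranges over $\{0,\dots,q-1\}^r$ and $\Theta_I\in B$. Let $I^*=(q-1,\dots,q-1)-I$, so that $C_K(z^{I^*}\Theta\,dz)=\Theta_I\,dz$. Since $t^{-2}c=t^{-2q}\Theta$, equations \eqref{eq:omega} and \eqref{eq:trace} give
\[
C(z^{I^*}F\omega)=d\Delta\wedge dy\wedge C_K(z^{I^*}t^{-2q}\Theta\,dz)=\Theta_I\,\omega.
\]
Whenever $\Theta_I\ne0$, Lemma~\ref{lem:cartierdeg} yields $q\,\delta(\Theta_I)\le\delta(z^{I^*})+\delta(F)-(q-1)|\delta|$. Adding $\delta(z^I)$ and maximizing over $I$, we obtain
\[
\delta(\Theta)\le(q-1)\,\delta(z_1\cdots z_r)+i\,\delta(f)+j\,\delta(uv)-(q-1)|\delta|.
\]
Compare this with~\eqref{eq:lower}, divide by $q-1$, and let $q\to\infty$. Since $j<\ell$ and $i/(q-1)\to1/\ell$, we get~\eqref{eq:goal}.
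\end{proof}

\section{Polynomial automorphisms}\label{sec:poly}

\subsection{The tie system}
Let $o=xyz_1\cdots z_r$, and let $M\subset R$ be the multiplicative semigroup generated by $X=Go$. For $V\in\mc V$, let $\mc S_V$ consist of the functions $s_{V,L}$. At most $r$ members of a coordinate system can lie in the base of $V$, so $d_V\ge2$ on $X$. Consequently
\begin{equation}\label{eq:atleast}
d_V(\xi^\alpha\xi'^\beta)=2\ell\quad\text{implies}\quad\ell\ge\alpha+\beta\qquad(\xi,\xi'\in X).
\end{equation}
The degree of $g\in G$ is the largest total degree of the image of a variable.

\begin{lemma}\label{lem:tame}
Suppose that $g\in G$ is elementary, or that $n\deg g<n+N-1$. Then no product $f=o^\alpha(go)^\beta$, with $\alpha,\beta\ge0$ not both zero, is a tie.
\end{lemma}

\begin{proof}
A weighted degree $\delta$ with positive weights is nontrivial on every base. So if $f$ were a tie, Proposition~\ref{prop:ineq} and~\eqref{eq:atleast} would give
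\[
\delta(f)\ge(\alpha+\beta)(|\delta|+N-1).
\]
Suppose $g$ adds a polynomial $P$ to one variable. Give that variable weight $\max\{1,\deg P\}$ and the others weight $1$. Then $\delta(o)=\delta(go)=|\delta|$, a contradiction. In the second case let $\delta$ be the total degree. Then $|\delta|=n$ and $\delta(f)\le(\alpha+\beta)\,n\deg g$, again a contradiction.
\end{proof}

\begin{proposition}\label{prop:polysystem}
These data form a tie system. The tame group fixes the vertex $\bar o$ of the associated tree, and $\#S(o,go)\le4\deg g$ for every $g\in G$.
\end{proposition}

\begin{proof}
Axiom~\ref{T1} is the case $\beta=0$ of Lemma~\ref{lem:tame}. Let $f$ be a tie for $V$, and let $V'\ne V$. If $V$ and $V'$ have the same base, then $s_{V,L}(f)\le0$ for all $L$ by~\eqref{eq:twolines}, and Lemma~\ref{lem:planes} gives $d_{V'}(f)>d_V(f)$. If the bases differ, neither contains the other: both have transcendence degree $r$ and are algebraically closed in the fraction field of $R$. So $d_{V'}$ is nontrivial on the base of $V$, and Proposition~\ref{prop:ineq} gives
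\begin{equation}\label{eq:gap}
d_{V'}(f)\ge\tfrac{N+1}{2}\,d_V(f)>d_V(f).
\end{equation}
This proves~\ref{T2}. By Lemma~\ref{lem:tame} and~\eqref{eq:segment}, affine and elementary automorphisms fix $\bar o$.

Finally let $V\in S(o,go)$, and let $f=o^\alpha(go)^\beta$ be a tie for $V$. Proposition~\ref{prop:ineq}, applied to the total degree, gives $d_V(f)\le2(\alpha+\beta)\deg g$. So one of the positive integers $d_V(o)$, $d_V(go)$ is at most $2\deg g$. By Proposition~\ref{prop:tree}\eqref{it:finite}, either of these integers determines $V$ within $S(o,go)$.
\end{proof}

\subsection{An automorphism which crosses one plane}
Put
\[
y'=y+t\Delta,\qquad x'=t^{-2}\bigl(\Delta-y'^{\,m}+mt\,y'^{\,2m-1}\bigr).
\]
Modulo $t^2R$ we have $y'\equiv y+ty^m$, so $y'^{\,m}-mt\,y'^{\,2m-1}\equiv y^m\equiv\Delta$. Thus $x'\in R$. The ring $R'=B[x',y']$ contains $\Delta$ and $y=y'-t\Delta$. Modulo $t^2R'$ we have $y\equiv y'-ty'^{\,m}$, so $y^m\equiv\Delta$. Thus $x\in R'$. Therefore $x\mapsto x'$, $y\mapsto y'$ defines a $B$--automorphism $\nu$ of $R$. Its Jacobian is $1$, because $t^2\,dx'\wedge dy'\wedge dz=d\Delta\wedge dy\wedge dz$. Automorphisms of this shape are well known; see \cite{EV}.

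Let $L_0=K+Ky$ and $L_1=K+Ky'$. These are distinct lines of $V_0$.

\begin{lemma}\label{lem:nu}
\leavevmode
\begin{enumerate}
\item\label{it:cross} $s_{V_0,L_0}(o)>0$, $s_{V_0,L_1}(\nu o)>0$, and $S(o,\nu o)=\{V_0\}$.
\item\label{it:inequiv} No element of the stabilizer of $V_0$ takes $L_0$ to $L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to factors in $K^*$, the leading forms of $o$ and $\nu o$ for $V_0$ are $y^{m+1}$ and $y'^{\,2m}$. This gives the two inequalities, so $V_0\in S(o,\nu o)$ by~\eqref{eq:twolines}. Suppose some other $V$ separates $o$ from $\nu o$, and let $f=o^\alpha(\nu o)^\beta$ be a tie for $V$. If the base of $V$ is not $K$, then \eqref{eq:atleast} and \eqref{eq:gap} give the contradiction
\[
6(\alpha+\beta)\ge d_{V_0}(f)\ge(N+1)(\alpha+\beta).
\]

So $V$ is a plane over $K$. The planes $V_-=K+Kx+Ky$ and $V_+=K+Kx'+Ky'$ are joined in $T_K$ by the path $V_-,L_0,V_0,L_1,V_+$. Neither of them is in $\mc V$, because $V_\pm\cap R$ generates the ring $R$ and $V_0\cap R$ does not. Thus $V$ is off this path, and a single line $L$ of $V$ points toward both $V_-$ and $V_+$. Every $s_{V_-,L'}(o)$ and every $s_{V_+,L'}(\nu o)$ is nonpositive, so Lemma~\ref{lem:planes} shows that $s_{V,L}$ is positive at both $o$ and $\nu o$. By~\eqref{eq:twolines}, the other members of $\mc S_V$ are negative at both. So $V$ does not separate them, which proves \eqref{it:cross}.

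Suppose $\sigma V_0=V_0$ and $\sigma L_0=L_1$. By Lemma~\ref{lem:integral}\eqref{it:stab}, $\sigma(y)\in B+k^*y'$ and $\sigma(t^2)\in k^*t^2$. So the leading form of $\sigma(x)=(\sigma(\Delta)-\sigma(y)^m)/\sigma(t^2)$ lies in $k^*t^{-2}(y+t\Delta)^m$. Its coefficient at $y^{m-1}\Delta$ lies in $k^*m\,t^{-1}$, and hence not in $B$. This contradicts Lemma~\ref{lem:integral}\eqref{it:coeff}.
\end{proof}

\subsection{Proofs of the main theorems}

\mainchi*

\begin{proof}
Choose $N\ge6$ with $nD<n+N-1$. For $V\in\mc V$ and $\xi\in X$, set $\varepsilon(V,\xi)=1$ if some $g\in G$ satisfies $gV=V_0$ and $s_{V_0,L_0}(g\xi)>0$. Otherwise set $\varepsilon(V,\xi)=0$. This function is $G$--invariant, and $\varepsilon(V,\xi)=\varepsilon(V,\xi')$ unless $V\in S(\xi,\xi')$. So
\[
\chi(g)=\sum_{V\in\mc V}\bigl(\varepsilon(V,o)-\varepsilon(V,go)\bigr)
\]
is a finite sum, with $|\chi(g)|\le\#S(o,go)$. By invariance,
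\[
\chi(gg')-\chi(g)=\sum_{V\in\mc V}\bigl(\varepsilon(V,go)-\varepsilon(V,gg'o)\bigr)=\chi(g'),
\]
so $\chi$ is a homomorphism.

By Lemma~\ref{lem:tame}, $\chi$ kills the elementary automorphisms and those of degree at most $D$, and therefore the tame group. If $g$ is locally finite, then $|j\chi(g)|\le4\deg g^j$ is bounded for $j\geq 1$, so $\chi(g)=0$. Finally, Lemma~\ref{lem:nu} and~\eqref{eq:twolines} give $\varepsilon(V_0,o)=1$ and $\varepsilon(V_0,\nu o)=0$, and no other $V$ contributes to $\chi(\nu)$. Thus $\chi(\nu)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ah} for $\Aut(\bA^n_k)$ and $\SAut(\bA^n_k)$]
Take
\[
t=\prod_{i=1}^rz_i^{N+2i}(z_i-1)^{N+2i+1}.
\]
The exponents are distinct. So by Lemma~\ref{lem:integral}\eqref{it:stab}, an element stabilizing $V_0$ preserves each of the ideals $(z_i)$ and $(z_i-1)$, and therefore fixes $K$ pointwise. It follows that the stabilizer of any $V\in\mc V$ fixes the base of $V$ pointwise.

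Let $a$ exchange $y$ with $z_1$, and let $b$ exchange $x$ with $z_1$. Both fix $o$. The base of $b^{-1}\nu^{-1}V_0$ contains $x$, and the base of $\nu aV_0$ contains $y'$, so neither plane is $V_0$. By Lemma~\ref{lem:axis}, $h=\nu a\nu b$ is loxodromic. An element fixing the four vertices in that lemma stabilizes all three planes, so it fixes $x,y',z_1,\dots,z_r$. The fraction field of $R$ is a finite extension of $k(x,y',z_1,\dots,z_r)$, so there are finitely many such elements. Thus $h$ is WPD. It has Jacobian $1$. Neither group is virtually cyclic, since both contain the additive group $k[y]$.
\end{proof}

\section{Cremona groups}\label{sec:cremona}

Our WPD element will be defined over the prime field, and it remains WPD in any subgroup containing it. We may therefore assume that $k$ is algebraically closed.

\putinbox{In this section $K_0=k(z_1,\dots,z_{n-1})$, $E=K_0(x)$ and $G=\Aut_k(E)\cong\Bir(\bP^n_k)$. We fix $N\in\{8n+1,8n+2\}$ which is nonzero in $k$, and put $\gamma=1+\sum z_i^N$. This defines a smooth hypersurface $\Gamma\subset\bP^{n-1}$, with valuation $w_0$ on $K_0$.}

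Finite-dimensional nonzero $k$--subspaces of $E$ are multiplied by taking spans of products. Let $o=\langle1,x,z_1,\dots,z_{n-1}\rangle$, and let $M$ be the semigroup generated by its orbit. For a valuation $v$, write $v(W)$ for the minimum of $v$ on $W$. This is additive in $W$.

Let $\mc V$ be the orbit of $K_0$. For $K\in\mc V$ put
\[
d_K(W)=-\sum_v\deg(v)\,v(W),
\]
where $v$ runs over the places of $E/K$. If we scale $W$ so that it consists of polynomials in $K_0[x]$ with no common factor, then $d_{K_0}(W)$ is their largest degree. Every member of $Go$ contains $1$ and generates $E$, so $d_K\ge1$ on $Go$ and on $M$.

With $W$ scaled in this way, define
\[
s_0(W)=2\bigl(v_1(W)-v_0(W)\bigr)-d_{K_0}(W),\qquad v_j\Bigl(\sum a_ix^i\Bigr)=\min_i\,(w_0(a_i)+ij).
\]
This function is additive, and depends only on the triple $(K_0,x,w_0)$. Let $\mc S$ be the orbit of that triple, with $\mc S_K$ the set of triples whose first entry is $K$.

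\subsection{Forms with a pole along $\Gamma$}
For a divisorial valuation $w$ and a rational pluricanonical form $\eta$, let $w(\eta)$ be the order of $\eta$ along the corresponding divisor. Put $\epsilon(w)=1$ if $w=w_0$, and $\epsilon(w)=0$ otherwise.

\begin{lemma}\label{lem:forms}
The $8$--canonical forms $\eta$ of $K_0$ with $w(\eta)\ge-\epsilon(w)$ for all divisorial $w$ are the forms $P\gamma^{-1}(dz)^{\otimes8}$, where $P$ is a polynomial of degree at most $N-8n$. The stabilizer of $w_0$ in $\Aut_k(K_0)$ is finite. Every valuation in the orbit of $w_0$ belongs to a hypersurface of $\bA^{n-1}$.
\end{lemma}

\begin{proof}
The listed forms are those whose only pole on $\bP^{n-1}$ is at most a simple one along $\Gamma$. Suppose the center of $w$ has codimension at least two. If the center is not in $\Gamma$, then $w(\eta)\ge0$. Otherwise choose local coordinates $\tau_i$ such that $\tau_1$ defines $\Gamma$ and $\tau_2$ vanishes on the center. The form $\dlog\tau$ has at most a simple pole along $w$, so $w(d\tau)\ge w(\tau_1)+w(\tau_2)-1\ge w(\tau_1)$. Again $w(\eta)\ge0$. This proves the first statement.

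The stabilizer of $w_0$ therefore preserves the very ample system $|\mc O(N-8n)|$. So it consists of projective transformations preserving $\Gamma$. There are finitely many of these, by \cite{MM} if $n\ge4$, and because $\Gamma$ has genus at least two if $n=3$.

If $w$ is in the orbit of $w_0$, then some nonzero $8$--canonical form has at most a simple pole along $w$ and no other pole. Its divisor on $\bP^{n-1}$ has degree $-8n$. So $w$ belongs to a hypersurface of degree at least $8n$, which cannot be the hyperplane at infinity.
\end{proof}

\subsection{The inequality}
We use the local Noether--Fano inequality. Let $A$ be a two-dimensional regular local ring, essentially of finite type over $k$. Let $J\subseteq A$ be an ideal with no common factor, and let $v$ be a divisorial valuation dominating $A$. If $a(v)$ is the order along $v$ of a generator of the canonical module of $A$, then
\begin{equation}\label{eq:nf}
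v(J)\le\operatorname{ord}(J)\,a(v).
\end{equation}
Indeed, $v$ is reached by blowing up a finite sequence of maximal ideals $\mathfrak m_i$ \cite{Abhyankar}. We have $a(v)=\sum v(\mathfrak m_i)$ and $v(J)=\sum m_i\,v(\mathfrak m_i)$, and the orders $m_i$ of the weak transforms of $J$ do not increase.

\begin{proposition}\label{prop:nf}
If $W\in M$ and $s_0(W)=0$, then $d_K(W)>d_{K_0}(W)$ for every $K\in\mc V$ other than $K_0$.
\end{proposition}

\begin{proof}
Scale $W$ as above, put $d=d_{K_0}(W)$, and regard the elements of $W$ as binary forms of degree $d$ over $K_0$. As $k$ is infinite, two of them, $f$ and $g$, have nonzero resultant $\rho\in K_0$.

Let $w$ be a divisorial valuation of $K_0$, with valuation ring $O$ and uniformizer $\varpi$. For $A\in\GL_2(K_0)$, let $\mu(A)$ be the least value of $w$ on the coefficients of the forms in $W\circ A$. The forms $\varpi^{-\mu(A)}W\circ A$ define an ideal sheaf $J_A$ on $\bP^1_O$ with no common factor. The resultant of the two forms coming from $f$ and $g$ has valuation
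\[
r(A)=w(\rho)+d^2w(\det A)-2d\,\mu(A)\ge0.
\]

\begin{claim*}
We can choose $A$ so that $J_A$ has order at most $d/2$ at every closed point, and $r(A)\ge\epsilon(w)\,d^2/8$.
\end{claim*}

Some form has nonzero reduction, so the orders of $J_A$ at closed points, weighted by degree, sum to at most $d$. If $w\ne w_0$, choose $A$ minimizing $r(A)$. A point of order $m>d/2$ would be rational. Moving it to the origin and multiplying the coordinate by $\varpi$ would change $r(A)$ by $d^2-2dm<0$. So there is no such point.

If $w=w_0$, take $A=1$. The equation $s_0(W)=0$ says that $J_A$ has order $d/2$ at $\mathfrak m=(\gamma,x)$, so its order elsewhere is at most $d/2$. The cokernel of the Sylvester matrix has length $r(A)$. It maps onto $O[x]/\mathfrak m^{d/2}$, whose length is at least $d^2/8$. This proves the claim.

Let $\omega=dx\wedge dz$ and $Z=\langle1,z_1,\dots,z_{n-1}\rangle$. We show that every place $v$ of $E/K$ satisfies
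\begin{equation}\label{eq:local}
v(\omega)-\tfrac2d\,v(W)\ge\tfrac18\bigl(v(\gamma)-v(Z)\bigr)-\tfrac1{d^2}v(\rho).
\end{equation}
If $v$ is trivial on $K_0$, then $(v(\omega),v(W))$ is $(0,0)$ or $(-2,-d)$, and both sides vanish. Otherwise $v|_{K_0}=ew$ with $e\ge1$. The residue field of $w$ has transcendence degree at least $n-2$, so $w$ is divisorial. Take $A$ as in the claim, and a corresponding affine coordinate $u$ on $\bP^1_O$ with $v(u)\ge0$. Let $a(v)$ be the order along $v$ of a generator of the canonical module of $O[u]$. On passing from $x$ to $u$, the denominator of the M\"obius transformation cancels from the left side of~\eqref{eq:local}, which becomes
\[
e\Bigl(w(dz)+w(\det A)-\tfrac2d\mu(A)\Bigr)+\Bigl(a(v)-\tfrac2d\,v(J_A)\Bigr).
\]
If $v$ is centered at a closed point, the second term is nonnegative by~\eqref{eq:nf}. If $v$ is centered at the generic point of the special fiber, it is zero. The first term is
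\[
e\Bigl(w(dz)+\frac{r(A)-w(\rho)}{d^2}\Bigr)\ge\frac e8\bigl(8w(dz)+\epsilon(w)\bigr)-\frac{v(\rho)}{d^2}.
\]
Lemma~\ref{lem:forms}, applied with $P\in Z$, gives $8w(dz)+\epsilon(w)\ge w(\gamma)-w(Z)$. This proves~\eqref{eq:local}.

Multiply \eqref{eq:local} by $\deg(v)$ and sum over the places of $E/K$. Since $E/K$ is a rational function field, $\omega$ contributes $-2$, while $\gamma$ and $\rho$ contribute $0$. We obtain
\[
-2+\tfrac2d\,d_K(W)\ge\tfrac18\,d_K(Z).
\]
The right side is positive because $K_0\not\subseteq K$.
\end{proof}

\subsection{A WPD element}

\mainah*

\begin{proof}
Only $\Bir(\bP^n_k)$ remains. Proposition~\ref{prop:nf} is~\ref{T2}. Let $b$ exchange $x$ with $z_1$; it fixes $o$. Both $d_{K_0}(o)$ and $d_{bK_0}(o)$ have the least possible value $1$, so \ref{T2} implies~\ref{T1}.

Let $\nu$ fix $K_0$ and send $x$ to $x/\gamma$. Then $s_0(o)=-1$ and $s_0(\nu o)=1$. For $W=o^\alpha(\nu o)^\beta$ we have $d_{K_0}(W)=\alpha+\beta\le d_K(W)$ for all $K$, so $W$ can be a tie only for $K_0$. Thus $S(o,\nu o)=\{K_0\}$.

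Consider a triple in $\mc S_{K_0}$ with valuation $w\ne w_0$. By Lemma~\ref{lem:forms}, $w(\gamma)=0$. So $v(o)=v(\nu o)$ for every extension $v$ of $w$ to $E$. Both spaces consist of polynomials in $x$ with no common factor and with largest degree one, so a change of coordinate rescales them by the same factor. Hence this triple does not separate them. It follows that an element fixing $\bar o$ and $\nu\bar o$ preserves $K_0$ and $w_0$. By Lemma~\ref{lem:forms}, such elements act on $K_0$ through a finite group.

Apply Lemma~\ref{lem:axis} with $a=b$. The fields $b^{-1}\nu^{-1}K_0=bK_0$ and $\nu bK_0$ contain $x$ and $x/\gamma$ respectively, so both differ from $K_0$. The group fixing the four vertices acts through finite groups on $K_0$ and on $bK_0$. These two fields generate $E$, so that group is finite, and $\nu b\nu b$ is WPD. Over any field, $\Bir(\bP^n_k)$ contains $\Aut(\bA^n_k)$, so it is not virtually cyclic.
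\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Wild automorphisms]\label{ex:wild}
Let $n\ge3$ and suppose $k$ does not have characteristic $2$. Put $t=(z_1\cdots z_{n-2})^6$ and $\Delta=t^2x+y^2$. Consider the automorphism of Nagata type which fixes each $z_i$ and sends
\[
x\mapsto x-2y\Delta-t^2\Delta^2,\qquad y\mapsto y+t^2\Delta.
\]
It fixes $\Delta$, so it stabilizes $V_0$, and it moves $L_0$. Hence $V_0$ separates $o$ from its image, and the automorphism is wild by Proposition~\ref{prop:polysystem}. In characteristic $2$ the same holds for the $B$--automorphism which fixes $\Delta=t^2x+y^3$ and sends $y$ to $y+t^2\Delta$.

In characteristic zero this example becomes tame after one variable is added \cite{Smith}. This is consistent with Proposition~\ref{prop:ineq}, because the new variable does not divide $t$.
\end{example}

\begin{example}[A/QI triples]
Let $G$ be one of the groups in Theorem~\ref{thm:ah}, acting on its tree $T$, and let $h_1,\dots,h_j$ be independent conjugates of a loxodromic WPD element. By \cite[Corollary 4.8]{AM}, sufficiently high powers of the $h_i$ generate a subgroup $H$ for which $(G,T,H)$ is an \emph{A/QI triple}. That is, $H$ is quasi-isometrically embedded in $T$ and the action of $G$ is acylindrical along it. By \cite[Proposition 4.11]{AM}, $H$ has finite height in $G$. This extends \cite[Example 7.2]{AM} to every dimension.
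\end{example}

\section{Questions}\label{sec:questions}

The tame group fixes a vertex of our tree, so Theorem~\ref{thm:ah} says nothing about it.

\begin{question}
Is the tame subgroup of $\Aut(\bA^n_k)$ acylindrically hyperbolic for $n\ge4$?
\end{question}

We have shown that our actions are acylindrical along certain subgroups, but not that they are acylindrical.

\begin{question}
Which loxodromic elements of these actions are WPD? Is there a natural cone-off on which the action is acylindrical?
\end{question}

Our inequality needs the coefficient of $x$ in $\Delta$ to vanish to high order. It does not apply to Nagata's original automorphism, for which $\Delta=zx+y^2$.

\begin{question}
Is Nagata's original automorphism wild in positive characteristic?
\end{question}

\begin{thebibliography}{BEW12}

\bibitem[AM21]{AM} C.~R. Abbott and J.~F. Manning, \emph{Acylindrically hyperbolic groups and their quasi-isometrically embedded subgroups}, arXiv:2105.02333.

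\bibitem[Abh56]{Abhyankar} S.~Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).

\bibitem[BEW12]{BEW} J.~Berson, A.~van den Essen, and D.~Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. 230 (2012).

\bibitem[BLZ21]{BLZ} J.~Blanc, S.~Lamy, and S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[CL13]{CL} S.~Cantat and S.~Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013).

\bibitem[DGO17]{DGO} F.~Dahmani, V.~Guirardel, and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem[Dan74]{Danilov} V.~I. Danilov, \emph{Non-simplicity of the group of unimodular automorphisms of an affine plane}, Mat. Zametki 15 (1974).

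\bibitem[DD89]{DD} W.~Dicks and M.~J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem[EV01]{EV} E.~Edo and S.~V\'en\'ereau, \emph{Length 2 variables of $A[x,y]$ and transfer}, Ann. Polon. Math. 76 (2001).

\bibitem[Ess00]{vdE} A.~van den Essen, \emph{Polynomial automorphisms and the Jacobian conjecture}, Birkh\"auser, 2000.

\bibitem[FM07]{FM} J.-P. Furter and S.~Maubach, \emph{Locally finite polynomial endomorphisms}, J. Pure Appl. Algebra 211 (2007).

\bibitem[HM13]{HM} C.~D. Hacon and J.~McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).

\bibitem[HW02]{HW} N.~Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[Jun42]{Jung} H.~W.~E. Jung, \emph{\"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. 184 (1942).

\bibitem[Kul53]{vdK} W.~van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wisk. (3) 1 (1953).

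\bibitem[Kur10]{Kuroda} S.~Kuroda, \emph{Shestakov--Umirbaev reductions and Nagata's conjecture on a polynomial automorphism}, Tohoku Math. J. 62 (2010).

\bibitem[LP19]{LP} S.~Lamy and P.~Przytycki, \emph{Acylindrical hyperbolicity of the three-dimensional tame automorphism group}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[LS24]{LS} H.-Y. Lin and E.~Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. 199 (2024).

\bibitem[Lon16]{Lonjou} A.~Lonjou, \emph{Non simplicit\'e du groupe de Cremona sur tout corps}, Ann. Inst. Fourier 66 (2016).

\bibitem[MM64]{MM} H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1964).

\bibitem[MO15]{MO} A.~Minasyan and D.~Osin, \emph{Acylindrical hyperbolicity of groups acting on trees}, Math. Ann. 362 (2015).

\bibitem[Nag72]{Nagata} M.~Nagata, \emph{On automorphism group of $k[x,y]$}, Kinokuniya, 1972.

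\bibitem[Osi16]{Osin} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Sar80]{Sarkisov} V.~G. Sarkisov, \emph{Birational automorphisms of conic bundles}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

\bibitem[SU04]{SU} I.~P. Shestakov and U.~U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. 17 (2004).

\bibitem[Smi89]{Smith} M.~K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra 58 (1989).

\bibitem[Zik23]{Zikas} S.~Zikas, \emph{Rigid birational involutions of $\mathbb P^3$ and cubic threefolds}, J. \'Ec. polytech. Math. 10 (2023).

\end{thebibliography}

\end{document}
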